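\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\dint}{\displaystyle\int}

\begin{document}
\title[Optimal placement of an obstacle]{Optimal placement of a spherical obstacle in Euclidean and Gauss space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be a bounded, convex domain of $\R^N$ and let $K$ be a ball of given radius, free to move inside $\Omega$. We prove, in every dimension and with no symmetry assumption, that the first Dirichlet eigenvalue of $\Omega\setminus K$ can be minimal, even locally, only when $K$ touches $\partial\Omega$. We also show that this fails in some smooth nonconvex domains. The proof rests on a second variation inequality for log-concave measures, which applies as well to the Hermite operator in unbounded convex domains and, under Neumann conditions on $\partial\Omega$, to nonspherical obstacles.
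\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a bounded domain of $\R^N$ ($N\ge2$) and let $K$ be a closed ball whose interior is contained in $\Omega$. The first eigenvalue of the problem
\begin{equation}\label{problem}
\left\{
\begin{array}{ll}
-\Delta v=\lambda v & \mbox{in }\Omega\setminus K\\[1mm]
v=0 & \mbox{on }\partial\Omega\cup\partial K
\end{array}
\right.
\end{equation}
is given by
$$
\lambda_1(\Omega\setminus K)=\min\left\{\frac{\dint_\Omega|Dv|^2dx}{\dint_\Omega v^2dx}:\ v\in H^1_0(\Omega)\setminus\{0\},\ v=0\mbox{ a.e. in }K\right\}.
$$
Keep the radius of $K$ fixed and let its center vary. By the Rellich theorem some position of $K$ minimizes $\lambda_1(\Omega\setminus K)$, and one expects that in this position $K$ touches $\partial\Omega$.

When $\Omega$ is itself a ball, the eigenvalue is largest in the concentric position and decreases as $K$ moves outwards (see \cite{He,HKK,Ke}). More generally, Harrell, Kr\"oger and Kurata \cite{HKK} prove that the eigenvalue is strictly monotone under translations normal to a hyperplane through the center of $K$, provided that the hyperplane reflects one side of $\Omega$ onto a proper subset of the other. This gives contact with the boundary for domains with enough reflection properties. In a general convex domain, however, there may be a central region that no such hyperplane meets, and there the method gives no information. The contact of the minimizing ball with the boundary of a general domain is listed as an open problem in Henrot's book \cite[Section 3.5]{H}. We show that the answer is positive for all convex domains and negative in general.

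\begin{theorem}\label{main}
Let $\Omega\subset\R^N$ be a bounded, convex domain and let $K\subset\Omega$ be a closed ball. Then there exist arbitrarily small vectors $h\in\R^N$ such that
\begin{equation}\label{decrease}
\lambda_1\big(\Omega\setminus(K+h)\big)<\lambda_1(\Omega\setminus K).
\end{equation}
Hence every ball which minimizes $\lambda_1(\Omega\setminus K)$, even locally, among the balls of the same radius touches $\partial\Omega$.

On the other hand, for every $N\ge2$ there is a bounded $C^\infty$ domain of $\R^N$, containing balls of radius $1$, in which no minimizing ball of radius $1$ touches the boundary.
\end{theorem}

The argument is not tied to the Lebesgue measure or to bounded sets. Let $d\gamma_N=(2\pi)^{-N/2}e^{-|x|^2/2}dx$ be the Gaussian measure, and consider the Hermite operator $-\Delta+x\cdot D$ in $L^2(d\gamma_N)$. By an \emph{obstacle} we mean the closure $K$ of a nonempty, bounded open set of class $C^\infty$. We denote its outward unit normal by $n$, and we call $K$ star-shaped if $(x-x_0)\cdot n\ge0$ on $\partial K$ for some point $x_0$.

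\begin{theorem}\label{second}
Let $\Omega\subseteq\R^N$ be a convex domain and let $K\subset\Omega$ be an obstacle. In each of the following cases the first eigenvalue in $\Omega\setminus K$, with the Dirichlet condition on $\partial K$, is strictly decreased by suitable, arbitrarily small translations of $K$:
\begin{itemize}
\item[(a)] the Hermite operator with the Dirichlet condition on $\partial\Omega$, if $K$ is a ball;
\item[(b)] the Hermite operator with the Neumann condition on $\partial\Omega$, if $K$ is star-shaped;
\item[(c)] the Laplacian with the Neumann condition on $\partial\Omega$, if $\Omega$ is bounded and $\R^N\setminus K$ is connected.
\end{itemize}
In {\rm(a)} and {\rm(b)} the domain $\Omega$ may be unbounded.
\end{theorem}

Our approximation step comes from the paper \cite{BCHT} by Brandolini, Chiacchio, Henrot and Trombetti. They obtain the sharp Gaussian Poincar\'e-Wirtinger inequality in unbounded convex domains by solving Neumann problems in an increasing sequence of smooth, bounded, convex subdomains and proving that the solutions converge. Now, division by the first eigenfunction of $\Omega$ turns the Dirichlet condition on $\partial\Omega$ in \eqref{problem} into the Neumann condition for a log-concave weight. This weight degenerates on $\partial\Omega$, as the Gaussian one does at infinity. We use the same approximation to carry a second order inequality from the subdomains to $\Omega$ (Theorem \ref{t-bochner}). This inequality shows that the partial derivatives of the eigenfunction are admissible variations, and that the sum of the corresponding second variations along $N$ orthogonal translations of $K$ has a sign (Theorem \ref{t-transl}).

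Some other ingredients have a long history. Testing with partial derivatives in a convex domain goes back to the instability theorem of Casten and Holland \cite{CH} and Matano \cite{M}; for log-concave measures it is used by Klartag \cite{Kl} and by Barthe and Klartag \cite{BK}. Second order estimates for weighted Neumann problems in convex sets, without obstacle, can be found in \cite{DL}. Division by the ground state, which is log-concave by \cite{BL}, is the starting point of \cite{SWYY}. This log-concavity also enters the recent work of Chen, Long and Zhang \cite{CLZ} on multiplicities of Dirichlet eigenvalues, and Sun's proof \cite{S} of Payne's nodal conjecture for convex domains of $\R^N$. Our nonconvex example is a ball divided by a spherical sieve, a device used for the nodal line problem in \cite{HHN}.

Further results on the placement of obstacles concern symmetric configurations \cite{EK,EH}, small holes \cite{F,KTW}, the maximization problem \cite{GM} and obstacles of variable shape \cite{HZ}. In \cite{H} it is also asked at which point the contact occurs and where the maximizing ball lies; we do not address these two questions.

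\section{Proof of Theorems \ref{main} and \ref{second}}

We begin with a weighted problem which contains all the positive statements. Let $\Omega\subseteq\R^N$ be a convex domain, possibly unbounded, and let $V\in C^\infty(\Omega)$ be convex. Nothing is assumed on the behaviour of $V$ near $\partial\Omega$. Set
$$
\rho=e^{-V},\qquad d\mu=\rho\,dx,\qquad L\psi=\Delta\psi-DV\cdot D\psi .
$$
For an open set $A\subseteq\Omega$, let $H^1(A,d\mu)$ be the Hilbert space of all $\psi\in H^1_{\rm loc}(A)$ such that $\psi,|D\psi|\in L^2(A,d\mu)$. For an obstacle $K\subset\Omega$ define
\begin{equation}\label{Lambda}
\Lambda(K)=\inf\left\{\frac{\dint_\Omega|D\psi|^2d\mu}{\dint_\Omega\psi^2d\mu}:\ \psi\in H^1(\Omega,d\mu)\setminus\{0\},\ \psi=0\mbox{ a.e. in }K\right\}.
\end{equation}

We fix $K$ and \emph{assume that this infimum is attained}; this will be checked in each application. Let $w\ge0$ be a minimizer and put $\Lambda=\Lambda(K)$. Since $w$ is not constant, $\Lambda>0$. We write $A=\Omega\setminus K$ and
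$$
\E(\varphi,\psi)=\int_A(D\varphi\cdot D\psi-\Lambda\varphi\psi)\,d\mu,\qquad \E(\psi)=\E(\psi,\psi).
$$
By elliptic regularity $w$ is smooth in $A$ up to $\partial K$, with $Lw=-\Lambda w$ in $A$ and $w=0$ on $\partial K$. From now on we redefine $w$ inside $K$ in such a way that $w\in C^\infty(\Omega)$. On $\partial K$ we have
\begin{equation}\label{onK}
Dw=(\partial_nw)\,n,\qquad \Delta w=\partial_nV\,\partial_nw .
\end{equation}
Fix $\chi\in C_0^\infty(\Omega)$ equal to $1$ in a neighbourhood of $K$. For $\varphi\in H^1(A,d\mu)$ the Euler equation of \eqref{Lambda} gives $\E(w,(1-\chi)\varphi)=0$. Integrating by parts in $\E(w,\chi\varphi)$ we then find
\begin{equation}\label{green}
\E(w,\varphi)=-\int_{\partial K}\varphi\,\partial_nw\,\rho\,d\sigma,\qquad\forall\varphi\in H^1(A,d\mu),
\end{equation}
where $\sigma$ denotes the surface measure.

There are two main steps. First we estimate the second derivatives of $w$, by approximating $\Omega$ from inside. Then we use this estimate to move the obstacle. The applications and the nonconvex example come last.

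\begin{theorem}\label{t-bochner}
The first derivatives of $w$ belong to $H^1(A,d\mu)$, and
\begin{equation}\label{bochner}
\sum_{i=1}^N\E(\partial_iw)+\int_A D^2V\,Dw\cdot Dw\,d\mu\le-\frac12\int_{\partial K}\partial_n|Dw|^2\,\rho\,d\sigma .
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t-bochner}]
Since convex bodies can be approximated by smooth ones, there are bounded, convex, $C^\infty$ domains $\Omega_k$ such that
$$
K\subset\Omega_1,\qquad\overline{\Omega}_k\subset\Omega_{k+1},\qquad\bigcup_k\Omega_k=\Omega .
$$
Let $A_k=\Omega_k\setminus K$ and let $\nu$ be the outward normal to $\partial\Omega_k$. Let $w_k$ be the solution, given by the Lax-Milgram theorem, of
\begin{equation}\label{prob_k}
\left\{
\begin{array}{ll}
-Lw_k+w_k=(\Lambda+1)w & \mbox{in }A_k\\[1mm]
w_k=0 & \mbox{on }\partial K\\[1mm]
\partial_\nu w_k=0 & \mbox{on }\partial\Omega_k .
\end{array}
\right.
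\end{equation}
The functions $V$ and $w$ are smooth on $\overline A_k$ and the two parts of the boundary are disjoint, so $w_k\in C^\infty(\overline A_k)$. For every $\varphi\in H^1(A_k)$ vanishing on $\partial K$ we have
\begin{equation}\label{weak}
\int_{A_k}(Dw_k\cdot D\varphi+w_k\varphi)\,d\mu=(\Lambda+1)\int_{A_k}w\varphi\,d\mu .
\end{equation}

Extend both $w_k$ and the vector field $Dw_k$ by zero to $A\setminus A_k$. We claim that
\begin{equation}\label{conv}
(w_k,Dw_k)\to(w,Dw)\quad\mbox{strongly in }L^2(A,d\mu).
\end{equation}
The choice $\varphi=w_k$ in \eqref{weak} shows that these pairs are bounded in $L^2(A,d\mu)$. Let $(z,Z)$ be the weak limit of a subsequence. This subsequence converges weakly in $H^1(A_j)$ for each fixed $j$. Hence $Z=Dz$, $z\in H^1(A,d\mu)$ and $z=0$ on $\partial K$. Any $\varphi\in H^1(A,d\mu)$ vanishing on $\partial K$ can be used in \eqref{weak}, and in the limit
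$$
\int_A(Dz\cdot D\varphi+z\varphi)\,d\mu=(\Lambda+1)\int_Aw\varphi\,d\mu .
$$
By \eqref{green} the same identity holds with $w$ in place of $z$. So $z=w$, and the whole sequence converges weakly. Taking again $\varphi=w_k$ in \eqref{weak} we get
$$
\lim_k\int_{A_k}(|Dw_k|^2+w_k^2)\,d\mu=(\Lambda+1)\int_Aw^2d\mu=\int_A(|Dw|^2+w^2)\,d\mu ,
$$
and \eqref{conv} follows. Moreover $w_k-w$ solves $L(w_k-w)=w_k-w$ in $A_k$ and vanishes on $\partial K$. By local elliptic estimates, $w_k\to w$ in $C^2$ on every compact subset of $A\cup\partial K$.

We now integrate over $A_k$ the Bochner identity
$$
\frac12L|Dw_k|^2=|D^2w_k|^2+D^2V\,Dw_k\cdot Dw_k+D(Lw_k)\cdot Dw_k ,
$$
where $|D^2w_k|^2=\sum_{i,j}(\partial_i\partial_jw_k)^2$. On $\partial\Omega_k$ the vector $Dw_k$ is tangential. Differentiating the relation $Dw_k\cdot\nu=0$ along it, and using the convexity of $\Omega_k$, we obtain
$$
\frac12\partial_\nu|Dw_k|^2=-D\nu\,Dw_k\cdot Dw_k\le0\quad\mbox{on }\partial\Omega_k .
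$$
Therefore, by \eqref{prob_k},
\begin{multline*}
\int_{A_k}\left(|D^2w_k|^2+D^2V\,Dw_k\cdot Dw_k\right)d\mu\\
\le\int_{A_k}\big((\Lambda+1)Dw-Dw_k\big)\cdot Dw_k\,d\mu-\frac12\int_{\partial K}\partial_n|Dw_k|^2\,\rho\,d\sigma .
\end{multline*}
The first integral on the right tends to $\Lambda\int_A|Dw|^2d\mu$ by \eqref{conv}. The second one converges thanks to the $C^2$ convergence on $\partial K$. On the left the integrand is nonnegative, because $V$ is convex, and it converges pointwise. Fatou's lemma gives $|D^2w|\in L^2(A,d\mu)$ and \eqref{bochner}.
\end{proof}

\begin{theorem}\label{t-transl}
Suppose that the infimum in \eqref{Lambda} is attained and that there is $\xi\in\R^N$ such that
\begin{equation}\label{xi}
(DV(x)-\xi)\cdot n(x)\ge0,\qquad\forall x\in\partial K .
\end{equation}
Suppose also that one of the following conditions holds:
\begin{itemize}
\item[(i)] $D^2V$ is positive definite on a dense subset of $\Omega$;
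\item[(ii)] $V=0$, $\Omega$ is bounded and $\R^N\setminus K$ is connected.
\end{itemize}
Then there exist arbitrarily small $h\in\R^N$ such that $\Lambda(K+h)<\Lambda(K)$.
\end{theorem}

If $K$ is a ball with center $a$, then \eqref{xi} holds with $\xi=DV(a)$ for every convex $V$, because $(DV(x)-DV(a))\cdot(x-a)\ge0$.

\begin{proof}[Proof of Theorem \ref{t-transl}]
Assume by contradiction that $\Lambda(K+h)\ge\Lambda$ for all small $h$. Fix a unit vector $\theta$ and a function $\varphi\in H^1(\Omega,d\mu)$ vanishing in a neighbourhood of $K$. For small $|t|$ define
$$
\psi_t(x)=\chi(x)\,w(x-t\theta)+(1-\chi(x))\big(w(x)-t\,\partial_\theta w(x)\big)+t\varphi(x),\qquad x\in\Omega .
$$
By Theorem \ref{t-bochner}, $\psi_t\in H^1(\Omega,d\mu)$. In a fixed neighbourhood of $K$ we have $\psi_t(x)=w(x-t\theta)$, so $\psi_t$ vanishes on $\partial(K+t\theta)$. Replacing $\psi_t$ by zero in $K+t\theta$ we obtain a test function for $\Lambda(K+t\theta)$. Hence
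\begin{equation}\label{J}
J(t):=\int_{\Omega\setminus(K+t\theta)}\left(|D\psi_t|^2-\Lambda\psi_t^2\right)d\mu\ge0 .
\end{equation}

Let us expand $J$ up to the second order. Setting $P=|Dw|^2-\Lambda w^2$, we can write
\begin{equation}\label{split}
J(t)=\E(\psi_t)+\int_K\big(P(x-t\theta)\rho(x)-P(x)\rho(x+t\theta)\big)\,dx .
\end{equation}
Since $w$ is smooth and $\chi$ has compact support,
$$
\psi_t=w+t(\varphi-\partial_\theta w)+\frac{t^2}2\chi\,\partial_\theta^2w+O(t^3)\quad\mbox{in }H^1(A,d\mu).
$$
Thus \eqref{green} yields
$$
\E(\psi_t)=2t\int_{\partial K}\partial_\theta w\,\partial_nw\,\rho\,d\sigma+t^2\left(\E(\partial_\theta w-\varphi)-\int_{\partial K}\partial_\theta^2w\,\partial_nw\,\rho\,d\sigma\right)+O(t^3).
$$
The integrand in \eqref{split} equals
$$
-t\,\partial_\theta(P\rho)+\frac{t^2}{2}\,\partial_\theta\big(\rho\,\partial_\theta P-P\,\partial_\theta\rho\big)+O(t^3),
$$
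and we integrate it by the divergence theorem. On $\partial K$ we have $P=(\partial_nw)^2$ and $\partial_\theta w=(\theta\cdot n)\,\partial_nw$. Collecting terms,
\begin{equation}\label{expansion}
J(t)=t\,F\cdot\theta+t^2\big(\E(\partial_\theta w-\varphi)+b(\theta)\big)+O(t^3),
\end{equation}
where
\begin{align*}
F&=\int_{\partial K}(\partial_nw)^2\,n\,\rho\,d\sigma,\\
b(\theta)&=\int_{\partial K}\left(\frac12\big(\partial_\theta P+P\,\partial_\theta V\big)\,\theta\cdot n-\partial_\theta^2w\,\partial_nw\right)\rho\,d\sigma .
\end{align*}
Inequality \eqref{J} holds for both signs of $t$. Hence $F=0$ and, if $e_1,\dots,e_N$ is the canonical basis,
\begin{equation}\label{stable}
\E(\partial_iw-\varphi)+b(e_i)\ge0,\qquad i=1,\dots,N,
\end{equation}
for every $\varphi\in H^1(\Omega,d\mu)$ vanishing near $K$.

On $\partial K$ we have $\partial_nP=\partial_n|Dw|^2$. Using \eqref{onK} we get
$$
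\sum_{i=1}^Nb(e_i)=\frac12\int_{\partial K}\left(\partial_n|Dw|^2-(\partial_nw)^2\,\partial_nV\right)\rho\,d\sigma .
$$
We add this to \eqref{bochner}. The terms containing $\partial_n|Dw|^2$ cancel and, since $F\cdot\xi=0$,
\begin{multline}\label{key}
\sum_{i=1}^N\big(\E(\partial_iw)+b(e_i)\big)\\
\le-\int_AD^2V\,Dw\cdot Dw\,d\mu-\frac12\int_{\partial K}(\partial_nw)^2\,(DV-\xi)\cdot n\,\rho\,d\sigma .
\end{multline}
Each summand on the left is nonnegative, by \eqref{stable} with $\varphi=0$. Both integrals on the right are nonnegative, by the convexity of $V$ and \eqref{xi}. Consequently
\begin{equation}\label{equality}
D^2V\,Dw\cdot Dw=0\ \mbox{ in }A,\qquad\E(\partial_iw)+b(e_i)=0,\quad i=1,\dots,N .
\end{equation}

In case (i) the first equality gives $Dw=0$ on a dense subset of $A$, hence in all of $A$. Then $\Lambda w=-Lw=0$ in $A$, a contradiction.

In case (ii) we use the second equality. Together with \eqref{stable} it gives $\E(\varphi)-2\E(\partial_iw,\varphi)\ge0$. Replacing $\varphi$ by its small multiples of either sign, we deduce
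\begin{equation}\label{neumann}
\E(\partial_iw,\varphi)=0\quad\mbox{for every }\varphi\in H^1(\Omega)\mbox{ vanishing near }K .
\end{equation}
We may assume $0\in\Omega$. Let $\eta=1-\chi$. Take $\varphi=\eta x_i$ in \eqref{neumann} and sum over $i$. As $\Delta w=-\Lambda w$ in $A$, we find
\begin{equation}\label{one}
\int_AD^2w\,x\cdot D\eta\,dx=\Lambda\int_A\eta\,(w+x\cdot Dw)\,dx .
\end{equation}
Next consider the vector field $Y$ with components $Y_i=\sum_j\partial_j(x_j\partial_iw-x_i\partial_jw)$. In $A$ we have $Y=D^2w\,x+(N-1)Dw+\Lambda w\,x$. The matrix $(x_j\partial_iw-x_i\partial_jw)$ is antisymmetric and $D\eta$ has compact support in $A$, so an integration by parts gives $\int_AY\cdot D\eta\,dx=0$. Moreover $\int_ADw\cdot D\eta\,dx=\Lambda\int_Aw\eta\,dx$ by \eqref{green}. Combining these two identities with \eqref{one} we obtain
\begin{align*}
0&=\int_A\big(N\eta w+\eta\,x\cdot Dw+w\,x\cdot D\eta\big)\,dx\\
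&=\int_\Omega{\rm div}(\eta w\,x)\,dx=\int_{\partial\Omega}w\,x\cdot\nu\,d\sigma ,
\end{align*}
where $\nu$ is now the outward normal to the Lipschitz boundary $\partial\Omega$. Since $w\ge0$ in $A$ and $x\cdot\nu\ge{\rm dist}(0,\partial\Omega)>0$, the trace of $w$ on $\partial\Omega$ vanishes. Then, by \eqref{green}, the extension of $w$ by zero outside $\Omega$ is a weak solution of $\Delta w+\Lambda w=0$ in the connected open set $\R^N\setminus K$. Being analytic, it vanishes identically there, which is again a contradiction.
\end{proof}

We can now prove Theorem \ref{second} and \eqref{decrease}. In case (c) the eigenvalue is \eqref{Lambda} with $V=0$. It is attained by the Rellich theorem, and \eqref{xi} holds with $\xi=0$, so Theorem \ref{t-transl} applies.

In case (b) the eigenvalue is \eqref{Lambda} with $V=|x|^2/2$. Condition (i) holds, and \eqref{xi} says precisely that $K$ is star-shaped. The infimum is attained because $H^1(\Omega,d\gamma_N)$ is compactly embedded in $L^2(\Omega,d\gamma_N)$. This embedding is proved in \cite{BCHT} for smooth convex domains with a uniform interior sphere condition. For a general convex domain, take the sets $\Omega_k$ as above, $y\in\Omega_1$ and $\psi\in H^1(\Omega,d\gamma_N)$. The field $\psi^2e^{-|x|^2/2}(x-y)$ has nonnegative flux through $\partial\Omega_k$, that is,
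$$
\int_{\Omega_k}x\cdot(x-y)\,\psi^2d\gamma_N\le\int_{\Omega_k}\big(N\psi^2+2\psi\,D\psi\cdot(x-y)\big)\,d\gamma_N .
$$
Using Young's inequality and letting $k\to\infty$ we get
\begin{equation}\label{hardy}
\int_\Omega|x-y|^2\psi^2d\gamma_N\le\left(4N+2|y|^2\right)\int_\Omega\psi^2d\gamma_N+16\int_\Omega|D\psi|^2d\gamma_N .
\end{equation}
Compactness follows from \eqref{hardy} and from the Rellich theorem in the bounded convex sets $\Omega\cap\{|x|<R\}$.

We treat \eqref{decrease} and case (a) together. For \eqref{decrease} let $dm=dx$ and $W=0$. For (a) let $dm=e^{-|x|^2/2}dx$ and $W=|x|^2/4$. Let $H^1_0(\Omega,dm)$ be the closure of $C_0^\infty(\Omega)$ in $H^1(\Omega,dm)$; it is compactly embedded in $L^2(\Omega,dm)$. Denote by $\lambda_1(\cdot)$ the first Dirichlet eigenvalue of the operator under consideration, and by $u>0$ the first eigenfunction of $\Omega$ \emph{without obstacle}. We define $\mu$, $V$ and $U>0$ by
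$$
d\mu=u^2dm=e^{-V}dx=U^2dx .
$$
Then $U$ is the Dirichlet ground state of $-\Delta+W$ in $\Omega$. It belongs to $H^1(\Omega)$ (use \eqref{hardy} in case (a)), it is analytic in $\Omega$, and it vanishes continuously on $\partial\Omega$. By the theorem of Brascamp and Lieb \cite[Theorem 6.1]{BL}, the Dirichlet ground state of $-\Delta+W$ is log-concave whenever $\Omega$ and $W$ are convex and $\int_\Omega e^{-tW}dx<\infty$ for all $t>0$. So $V$ is convex. Being log-concave and square integrable, $U$ also tends to zero at infinity. Hence the sets $\{U\ge\varepsilon\}$, $\varepsilon>0$, are compact subsets of $\Omega$.

If $\psi\in H^1(\Omega,d\mu)$ has compact support, testing the equation of $u$ with $u\psi^2$ gives
\begin{equation}\label{ground}
\int_\Omega|D(u\psi)|^2dm=\int_\Omega|D\psi|^2d\mu+\lambda_1(\Omega)\int_\Omega\psi^2d\mu .
\end{equation}
Such functions are dense in $H^1(\Omega,d\mu)$. Indeed, by truncation it suffices to approximate a bounded $\psi$. The functions $\zeta_\varepsilon=\min\{1,(U/\varepsilon-1)^+\}$ have compact support, tend to $1$ pointwise as $\varepsilon\to0$, and satisfy
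$$
\int_\Omega|D\zeta_\varepsilon|^2d\mu\le4\int_{\{\varepsilon<U<2\varepsilon\}}|DU|^2dx\to0 ,
$$
so that $\zeta_\varepsilon\psi\to\psi$. It follows that $\psi\mapsto u\psi$ is an isomorphism of $H^1(\Omega,d\mu)$ onto $H^1_0(\Omega,dm)$, and that \eqref{ground} holds for all $\psi\in H^1(\Omega,d\mu)$. Therefore, for every closed ball $K\subset\Omega$, the infimum in \eqref{Lambda} is attained and
$$
\lambda_1(\Omega\setminus K)=\lambda_1(\Omega)+\Lambda(K).
$$

Condition \eqref{xi} holds because $K$ is a ball, so only (i) has to be checked. Let $y$ be a minimum point of $V$. For small $\varepsilon>0$ the minimum of $V(x)-\varepsilon|x-y|^2$ on the compact set $\{V\le V(y)+1\}$ is attained at an interior point, where $D^2V\ge2\varepsilon I$. Thus the nonnegative analytic function $\det D^2V$ is not identically zero, and so it is positive on a dense set. Theorem \ref{t-transl} now gives \eqref{decrease} and (a).

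\medskip

It remains to construct the nonconvex domain of Theorem \ref{main}. We enclose the obstacle in a slightly larger spherical sieve. The eigenvalue then behaves like the capacity of the condenser formed by the obstacle and the sieve, which is smallest in the concentric position. We first replace the sieve by a potential concentrated on a sphere.

Write $B_R(a)$ for the open ball of center $a$ and radius $R$, and $B_R=B_R(0)$. For $0<\delta<1/2$ and $\beta>0$ set
$$
s=1+\delta,\qquad\Sigma=\partial B_s,\qquad G=B_2\setminus\overline B_s,
$$
$$
q(v)=\int_{B_2}|Dv|^2dx+\beta\int_\Sigma v^2d\sigma,\qquad v\in H^1_0(B_2).
$$
Let $\lambda$ be the minimum of $q(v)$ among the functions vanishing in $B_1$ with $\int v^2dx=1$. The first Dirichlet eigenfunction of $G$, extended by zero, is a competitor. It is not a minimizer, since otherwise it would solve $\Delta v+\lambda v=0$ in $B_2\setminus\overline B_1$ and vanish on an open subset. Hence
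$$
\lambda<\lambda_1(G)\le\lambda_*:=\lambda_1(B_2\setminus\overline B_{3/2}).
$$
We claim that $\delta$ and $\beta$ can be chosen so that, for every unit vector $\omega$,
\begin{equation}\label{claim}
q(v)>\lambda\int_{B_2}v^2dx\qquad\mbox{if }v\in H^1_0(B_2)\setminus\{0\}\mbox{ and }v=0\mbox{ in }B_1(\delta\omega).
\end{equation}

Take such a function $v$. In $G$ write $v=\bar v+\tilde v$, where $\bar v$ is the mean of $v$ over the spheres centered at the origin. This decomposition is orthogonal in $L^2(G)$, in $L^2(\Sigma)$ and for the Dirichlet integral over $G$. Let $c$ be the value of $\bar v$ on $\Sigma$. Extending $\bar v$ to $B_s$ as $c(|x|-1)^+/\delta$ and using the definition of $\lambda$, we get
\begin{equation}\label{radial}
\int_G\left(|D\bar v|^2-\lambda\bar v^2\right)dx+\beta c^2\sigma(\Sigma)\ge-\frac{c^2}{\delta}\,\sigma(\Sigma).
\end{equation}
Next, there is $\beta_0=\beta_0(\delta,N)$ such that
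\begin{equation}\label{nonradial}
\int_G\left(|D\tilde v|^2-\lambda_1(G)\,\tilde v^2\right)dx+\beta_0\int_\Sigma\tilde v^2d\sigma\ge0
\end{equation}
for all $\tilde v\in H^1(G)$ which vanish on $\partial B_2$ and have zero spherical means. Otherwise, letting $\beta_0\to\infty$, we would obtain by compactness a first Dirichlet eigenfunction of $G$ with zero spherical means, which is impossible.

Consider now $B_s$. The ray from the origin with direction $\theta$ leaves $B_1(\delta\omega)$ at the distance
$$
r(\theta)=\delta\,\omega\cdot\theta+\sqrt{1-\delta^2+\delta^2(\omega\cdot\theta)^2}\ge1-\delta .
$$
The length $\ell=s-r(\theta)$ satisfies $\ell\le2\delta$ and $\ell\le\delta(1+\delta-\omega\cdot\theta)$. Let $I(\theta)=\int_{r(\theta)}^s|\partial_rv(r\theta)|^2dr$. For almost every $\theta$ we have $v(s\theta)^2\le\ell\,I(\theta)$ and $\int_{r(\theta)}^sv(r\theta)^2dr\le\ell^2I(\theta)$. Put
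$$
\kappa=\left(\frac{1-\delta}{1+\delta}\right)^{N-1}-4\lambda_*\delta^2,\qquad g(x)=\frac{\kappa}{1+\delta-\omega\cdot x/|x|}\quad(x\in\Sigma).
$$
If $\kappa>0$, integration in polar coordinates gives
\begin{equation}\label{inner}
\int_{B_s}\left(|Dv|^2-\lambda v^2\right)dx\ge\kappa s^{N-1}\int_{\partial B_1}I(\theta)\,d\sigma\ge\frac1\delta\int_\Sigma g\,v^2d\sigma .
\end{equation}
The mean value $\bar g$ of $g$ on $\Sigma$ does not depend on $\omega$. As $\delta\to0$ we have $\kappa\to1$. Pairing $\theta$ with $-\theta$ and using Fatou's lemma, we see that $\liminf_{\delta\to0}\bar g$ is at least the mean value of $(1-(\omega\cdot\theta)^2)^{-1}$ on $\partial B_1$, which exceeds $1$.

We fix $\delta$ such that $\kappa>0$ and $\bar g>1$, and then $\varepsilon\in(0,1)$ such that $(1-\varepsilon)\bar g>1$. On $\Sigma$ we have $v^2\ge(1-\varepsilon)c^2-\tilde v^2/\varepsilon$. Adding \eqref{radial}, \eqref{nonradial} and \eqref{inner} we obtain
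$$
q(v)-\lambda\int_{B_2}v^2dx\ge\frac{(1-\varepsilon)\bar g-1}{\delta}\,c^2\sigma(\Sigma)+\left(\beta-\beta_0-\frac{\max g}{\varepsilon\delta}\right)\int_\Sigma\tilde v^2d\sigma .
$$
None of $\delta$, $\varepsilon$, $\beta_0$, $\max g$ depends on $\beta$ or $\omega$, so we can fix $\beta$ such that the last coefficient is positive. This proves \eqref{claim} unless $v=0$ on $\Sigma$. In that case \eqref{claim} follows from $\lambda<\lambda_1(G)$ and from the first inequality in \eqref{inner}.

To pass from $q$ to a true domain we use the approximation theorem of Dal Maso and Malusa \cite{DM}, applied to the Radon measure $\beta\sigma|_\Sigma$, which does not charge sets of zero capacity. Divide $\R^N$ into cubes of side $1/j$. In each cube $Q$ with $\sigma(Q\cap\Sigma)>0$ take the concentric closed ball whose capacity, relative to the open ball inscribed in $Q$, equals $\beta\sigma(Q\cap\Sigma)$. Let $T_j$ be the union of these balls and let $O_j=B_2\setminus T_j$. The theorem states that, for every $f\in H^{-1}(B_2)$, the solutions $z_j\in H^1_0(O_j)$ of $-\Delta z_j=f$ in $O_j$, extended by zero, converge weakly in $H^1_0(B_2)$ to the solution $z\in H^1_0(B_2)$ of
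\begin{equation}\label{relaxed}
-\Delta z+\beta z\,\sigma|_\Sigma=f .
\end{equation}
The balls are pairwise disjoint and $T_j\to\Sigma$ in the Hausdorff distance. So, for large $j$, $O_j$ is a bounded $C^\infty$ domain containing $\overline B_1$.

Given $z\in H^1_0(B_2)$, define $f$ by \eqref{relaxed}. The corresponding functions $z_j$ satisfy $\int|Dz_j|^2dx=\langle f,z_j\rangle\to q(z)$. This has two consequences. First, if $v_j\in H^1_0(O_j)$ and $v_j\rightharpoonup z$ in $H^1_0(B_2)$, then
\begin{equation}\label{liminf}
\liminf_j\int_{B_2}|Dv_j|^2dx\ge\lim_j\big(2\langle f,v_j\rangle-\langle f,z_j\rangle\big)=q(z).
\end{equation}
Second, let $z$ be a minimizer in the definition of $\lambda$, and let $\zeta\in C_0^\infty(B_s)$ be equal to $1$ in $B_1$. For large $j$ the function $z_j-z$ is harmonic in a fixed neighbourhood of the support of $\zeta$, and it tends to zero in $L^2$. Hence $\zeta(z_j-z)\to0$ in $H^1_0(B_2)$. The functions $z_j-\zeta(z_j-z)$ belong to $H^1_0(O_j)$ and vanish in $B_1$, and therefore
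\begin{equation}\label{limsup}
\limsup_j\lambda_1(O_j\setminus\overline B_1)\le\lambda .
\end{equation}

Suppose that, for infinitely many $j$, some minimizing ball $B_1(a_j)\subset O_j$ touches $\partial O_j$. Along a subsequence $a_j\to a$, with $|a|\le1$. The open ball $B_1(a)$ cannot meet $\Sigma$, because $T_j\to\Sigma$; so $|a|\le\delta$. If $|a|<\delta$, then $B_1(a_j)$ would not touch $\partial O_j$ for large $j$. Hence $|a|=\delta$. By minimality and \eqref{limsup}, the $L^2$-normalized first eigenfunctions of $O_j\setminus\overline{B_1(a_j)}$ are bounded in $H^1_0(B_2)$. A subsequence converges, weakly in $H^1_0(B_2)$ and strongly in $L^2(B_2)$, to a function $v$ which vanishes in $B_1(a)$ and satisfies $\int v^2dx=1$. From \eqref{liminf} and \eqref{limsup} we get $q(v)\le\lambda$, which contradicts \eqref{claim}. Thus for all large $j$ no minimizing ball of radius $1$ touches $\partial O_j$, and the proof of Theorem \ref{main} is complete. \qed

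\end{document}
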